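\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\St}{St}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\ff}{\mathfrak{f}}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
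\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rems}{Remarks}[section]

\title[Indivisibility of relative class numbers]{On the indivisibility of relative class numbers of totally real fields with prescribed completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2015, Andrew Wiles showed that imaginary quadratic fields of class number prime to a given odd prime $p$ exist under a wide range of local conditions. We solve the analogous problem for totally real extensions of any degree $n$ of any totally real field, for every $p>n$ and all local conditions: infinitely many such extensions have Galois group $S_n$ and the same $p$-class group as the base field. The proof is a descent on the $p$-adic valuation of the class number. It uses a theta series with torsion coefficients, whose Fourier coefficients are refined $\mathscr{L}$-invariants.
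\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

Let $F$ be a totally real number field, $n\geq 2$ an integer and $p>n$ a prime. The heuristics of Henri Cohen, Hendrik Lenstra and Jacques Martinet \cite{CL,CM} predict that a positive proportion of the totally real extensions of $F$ of degree $n$ and Galois group $S_n$ have the same $p$-class group as $F$. One expects this to persist when finitely many completions of the extension are prescribed (\textit{cf.} \cite{BV,Wood}). In this paper we prove that there are always infinitely many such extensions. We assume nothing about $F$ or about the prescribed completions.

\subsection{Some notation}
If $K$ is a number field, we denote by $\Cl_K$ its class group and by $h_K$ its class number. If $K/F$ has degree $n$, then $\Cl_F\otimes\Z_p$ is a direct summand of $\Cl_K\otimes\Z_p$, since $p\nmid n$. We let
$$A_K=(\Cl_K\otimes\Z_p)/(\Cl_F\otimes\Z_p).$$
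Its order is the $p$-part of $h_K/h_F$.

A \emph{local condition} $\cE$ consists of a finite set $S$ of finite places of $F$ and, for each $\fv\in S$, an \'etale $F_\fv$-algebra $\cE_\fv$ of degree $n$. We denote by $\cF(\cE)$ the set of isomorphism classes of totally real extensions $K/F$ of degree $n$, whose Galois closure has group $S_n$, such that $K\otimes_FF_\fv\simeq\cE_\fv$ for all $\fv\in S$.

\subsection{The indivisibility problem}
The heuristics have the following qualitative form.

\begin{conj}\label{conj_main}
For every local condition $\cE$, there are infinitely many $K\in\cF(\cE)$ such that $A_K=0$.
\end{conj}

Most of the literature concerns quadratic extensions. For $p=3$ one can count cubic fields, as was done by Davenport--Heilbronn \cite{DH} and Datskovsky--Wright \cite{DW}. For larger $p$, the basic result is the following.

\begin{thm}[Ono \cite{Ono}, Byeon \cite{Byeon}]
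If $p\geq 5$, infinitely many real quadratic fields have class number prime to $p$.
\end{thm}

\begin{rems}
\begin{enumerate}
\item The imaginary quadratic analogue is due to Hartung \cite{Hartung}, and was made quantitative by Kohnen and Ono \cite{KO}. Wiles \cite{Wiles} allowed local conditions subject to some congruence restrictions; see also \cite{Bruinier,Beckwith}.
\item Modular forms of half-integral weight typically turn one field with the desired property into infinitely many. Finding the first one is a separate problem. Its existence is a hypothesis in the general theorem of Lecouturier and Maire \cite{LM} on ray class groups of real quadratic fields. There is a similar hypothesis in the work of Ho\`ang \cite{Hoang} on CM extensions of totally real fields.
\item For $n\geq 3$, the geometry of numbers gives results on odd class numbers \cite{BV,HSV}. It has not been made to work for primes $p>n$.
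\end{enumerate}
\end{rems}

\subsection{The result in arbitrary degree}
We prove Conjecture \ref{conj_main}.

\begin{thm}[Main theorem]\label{main_thm}
Let $F$ be a totally real field, $n\geq 2$ an integer, $p>n$ a prime and $\cE$ a local condition. There are infinitely many $K\in\cF(\cE)$ for which the natural map
$$\Cl_F\otimes\Z_p\longrightarrow\Cl_K\otimes\Z_p$$
is an isomorphism.
\end{thm}

The prime $p$ may divide the class number or the discriminant of $F$. The set $S$ may contain places above $2p$, and the algebras $\cE_\fv$ may be wildly ramified. The condition $p>n$ says that $p$ does not divide the order of $S_n$. Some condition is needed: if $p\mid n$, genus theory shows that many totally ramified primes force the $p$-class group to grow. Our method says nothing about primes $p\leq n$ or about fields with a complex place, and it does not give a positive proportion.

\subsection{Strategy of the proof}
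Let $p^t$ be the smallest order of $A_K$ for $K\in\cF(\cE)$, attained at a field $K_0$. We assume $t\geq 1$ and derive a contradiction in three steps.

The first step is to construct theta series modulo $p^t$. Totally real subfields of a division algebra of degree $n$ give compact tori in a locally symmetric space, and these are special cycles in the sense of Kudla and Millson \cite{KM}. The integral over these tori of a cup product of discrete logarithms is a class number times a tame regulator; for real quadratic fields this quantity is the one studied in \cite{LM}. Such a cup product need not lift to characteristic zero, so we prove the required modularity directly (Theorem \ref{thm_theta}). We decompose cycles into modular symbols in the sense of Ash and Rudolph \cite{AR}, whose theta series are built from Eisenstein series (compare \cite{Branchereau}).

By the definition of $t$, the resulting series vanish modulo $p^t$. The second step is to take their ``tame derivative'' at an auxiliary prime $\ell\equiv 1 \pmod{p^{2t}}$. This replaces the class number by the trace of $\log\circ\ord^{-1}$ on the $\ell$-units, multiplied by the class number, where $\log$ is a discrete logarithm modulo $\ell$. This trace is a refined $\mathscr L$-invariant of the kind introduced by Mazur--Tate \cite{MT} and Gross \cite{Gross}. It is produced by a local cohomology class, in the spirit of the classes used by Spiess \cite{Spiess} for exceptional zeros. We compute its orbital integrals by a fixed point argument, as in Treumann--Venkatesh \cite{TV}. The key point is that, since the underived series vanish, the derived series has level prime to $\ell$. It therefore satisfies a Sturm bound which does not depend on $\ell$.

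The third step is to choose $\ell$. When $p^t$ divides the class number, the derived coefficient is governed by a Frobenius condition on $\ell$, as in Kolyvagin's method \cite{Kolyvagin}. We can thus kill the contribution of finitely many fields and keep that of $K_0$. Comparing the expansions at two cusps, as in \cite{Bruinier}, gives the contradiction.

\subsection{Applications}
Since the base field is arbitrary, Theorem \ref{main_thm} can be iterated.

\begin{thm}\label{thm_realization}
Let $p$ be an odd prime and let $A$ be the $p$-class group of some totally real field of degree $d$. If $m\geq 2$ has all its prime factors less than $p$, then $A$ is the $p$-class group of infinitely many totally real fields of degree $dm$.
\end{thm}

The freedom at the places above $p$ has the following consequence in Iwasawa theory.

\begin{thm}\label{thm_iwasawa}
Keep the notation of Theorem \ref{main_thm}. Assume that $p\nmid h_F$, that $F$ has a single place $\fp$ above $p$, that $\fp\in S$ and that $\cE_\fp$ is a field. Then for infinitely many $K\in\cF(\cE)$, every layer of the cyclotomic $\Z_p$-extension of $K$ has class number prime to $p$. In particular, Greenberg's conjecture $\lambda=\mu=0$ holds for these fields.
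\end{thm}

\section{Proof of the main theorem}

\subsection{Notation and conventions}\label{sec_notation}
Let $d=[F:\Q]$, $s=dn(n-1)/2$ and $u=d(n-1)$. Fix an integer $t\geq 1$ and a place $\fp$ of $F$ above $p$. Let $\mathcal O\subset\overline{\Q}\subset\mathbf C$ be the valuation ring of a place above $p$, let $\mathfrak m$ be its maximal ideal and let $R=\mathcal O/p^t\mathcal O$. We write $C_c^\infty$ for locally constant functions with compact support; their values are in $R$ unless we say otherwise.

Let $D$ be a central division algebra of degree $n$ over $F$, split at the real places; it will be chosen in \S\ref{sec_conclusion}. Let $G$ be the algebraic group $D^\times/F^\times$, and let $\Gamma$ be the intersection of $G(F)$ with the identity component of $G(F\otimes\R)$. The group $G$ acts on functions on $D$ by $(g\phi)(v)=\phi(g^{-1}vg)$. We consider $D$ as a quadratic space over $\Q$ with
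$$Q(v)=\Tr_{F/\Q}\trd(v^2),\qquad (v,v')=Q(v+v')-Q(v)-Q(v').$$

Let $X$ be the symmetric space of $G(F\otimes\R)$. Its points are $d$-tuples of scalar products on $\R^n$ up to scaling, and $\dim X=s+u$. For $x\in X$, the skew-adjoint elements of $D\otimes\R$ form a maximal negative definite subspace $z(x)$, of dimension $s$. We orient $X$ and the bundle of the $z(x)$; both orientations are preserved by $\Gamma$.

We call $v$ \emph{regular} if its reduced characteristic polynomial is separable. If $v\in D$ is regular, then $K=F[v]$ is a field of degree $n$ and the stabilizer of $v$ is the torus $T=K^\times/F^\times$. Let
$$X_v=\{x\in X : v\perp z(x)\}$$
be the locus where $v$ is self-adjoint. It is empty unless $K$ is totally real. In that case $Q(v)>0$ and $X_v\simeq\R^u$ is a flat on which $T(F)$ acts by translations. It is cut out transversally, since $y\mapsto[y,v]$ maps self-adjoint elements onto skew-adjoint ones. In particular it is co-oriented.

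Fix $k\geq 5$ such that $w=(dn^2+k)/2$ is an integer, and let $V=D\oplus\Q^k$, with the sum of squares on $\Q^k$. The Weil representation gives an action of $\SL_2(\widehat\Z)$ on $C_c^\infty(V\otimes\A_f,\mathbf C)$. For an odd prime $r$ and a place $\fv\mid r$ of $F$, it also gives an action of $\SL_2(\Z_r)$ on $C^\infty_c(D_\fv,\mathbf C)$. These actions are compatible with orthogonal sums, commute with $G$, and fix the characteristic functions of self-dual lattices at odd primes. The Weyl element acts by the Fourier transform, up to a root of unity. For $r\nmid 2p$, functions with values in $\mathcal O$ are preserved.

Let $\cS\subset C_c^\infty(D\otimes\A_f,\mathcal O)$ be the module of functions which vanish at all elements whose component at $\fp$ is not regular. It has commuting actions of $\Gamma$ and of $\prod_{r\nmid 2p}\SL_2(\Z_r)$. If $2p\mid N$, let $\cS(N)$ be the submodule of those $\phi$ such that $\phi\otimes 1_{\widehat\Z^k}$ is fixed by the principal congruence subgroup of level $N$ of $\prod_{r\mid N}\SL_2(\Z_r)$.

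Finally, $\SL_2(\widehat\Z)$ acts on holomorphic modular forms of integral weight and congruence level. Congruences between such forms refer to their $q$-expansions at infinity. We use two classical facts.
\begin{itemize}
\item The $q$-expansion principle \cite[VII, Corollaire 3.12]{DR}: for $r\neq p$, the group $\SL_2(\Z_r)$ preserves the forms with coefficients in $\mathcal O$. Hence it preserves congruences between them.
\item Sturm's bound \cite{Sturm}: if a form of weight $w'$ on $\Gamma(N)$ has coefficients in $\mathcal O$ and is non-zero modulo $\mathfrak m$, then it has a unit coefficient with exponent at most $w'[\SL_2(\Z):\Gamma(N)]/12$.
\end{itemize}

\subsection{Construction of theta series modulo $p^t$}
Consider the singular simplices of $X$ whose faces of dimension $<s$ avoid $X_v$ for all regular $v$. By general position, they span a resolution of $\Z$ by $\Gamma$-modules. For such an $s$-simplex $\sigma$, the intersection number $\sigma\cdot X_v$ is defined. For $\nu\in\Q$, the finite sums
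$$a_\nu(\sigma,\phi)=\sum_{v\in D,\ Q(v)=\nu}(\sigma\cdot X_v)\,\phi(v)$$
define a class $a_\nu\in H^s(\Gamma,\Hom(\cS,R))$. For $y\in H_s(\Gamma,\cS\otimes R)$, we let
$$\Theta(y)=\sum_{\nu>0}\langle a_\nu,y\rangle\, q^\nu .$$
We say that $y$ has \emph{level $N$} if it comes from $H_s(\Gamma,\cS(N)\otimes R)$. Note that this imposes nothing at the primes not dividing $N$.

\begin{thm}\label{thm_theta}
Let $y\in H_s(\Gamma,\cS\otimes R)$.
\begin{enumerate}
\item\label{theta_i} If $\Theta(y)=0$, then $\Theta(\gamma y)=0$ for all $r\nmid 2p$ and $\gamma\in\SL_2(\Z_r)$.
\item\label{theta_ii} Assume that $y$ has level $N$ and that $\Theta(\gamma y)=\Theta(y)$ for all $\gamma\in\prod_{r\nmid N}\SL_2(\Z_r)$. If the coefficients of $\Theta(y)$ vanish for $\nu\leq B(N):=w[\SL_2(\Z):\Gamma(N)]/12$, then $\Theta(y)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
The positive index of $V$ exceeds its negative index $s$ by at least $5$. By Meyer's theorem, $V$ is the sum of $s$ hyperbolic planes and of a non-zero positive definite space. The Tits building of $\SO(V)$ is the complex of flags of non-zero totally isotropic subspaces of $V$. Its apartments are given by \emph{frames} $(e_i,f_i)_{1\leq i\leq s}$ of mutually orthogonal hyperbolic pairs.

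Let $b=(1,0,\ldots,0)\in\Q^k$; this vector is fixed by $\Gamma$. We call a totally isotropic subspace \emph{good} if it is not orthogonal to $b$. Let $\mathcal P$ be the subcomplex of flags of good subspaces. A frame is good if its $2s$ lines are good; its apartment then lies in $\mathcal P$.

\begin{lem}\label{lem_building}
The reduced homology of $\mathcal P$ is concentrated in degree $s-1$, and $\St:=\widetilde H_{s-1}(\mathcal P,\Z)$ is generated by the apartments of good frames.
\end{lem}
\begin{proof}
Every simplex of $\mathcal P$ lies in a chamber $C'$ of $\mathcal P$. Such a chamber lies in the apartment of a good frame. Indeed, its first line is good, so we may choose a basis $(e_i)$ adapted to $C'$ with all $(e_i,b)\neq 0$. Complete it to a frame. Then replace each $f_i$ in turn by $f_i+x-Q(x)e_i$, where $x\ne0$ is orthogonal to the current frame. After scaling $x$, this vector is not orthogonal to $b$.

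Fix a chamber $C_0$. The set of $g\in\SO(V)$ such that $gC_0$ is opposite to $C'$ and spans with it the apartment of a good frame is Zariski open. It is non-empty by what precedes, and the rational points of $\SO(V)$ are Zariski dense. Hence every finite subcomplex of $\mathcal P$ lies in a union of apartments of good frames which contain a common chamber $C$. This union contains all minimal galleries from $C$ to its chambers. So the proof of the Solomon--Tits theorem \cite[Theorem 4.73]{AB}, which adds the chambers in order of their distance from $C$, applies to it. It shows that the union is a wedge of $(s-1)$-spheres, given by these apartments.
\end{proof}

Let $\DD$ be the space of negative definite $s$-planes in $V\otimes\R$. It contains $X$ via $x\mapsto z(x)$. In the Borel--Serre bordification of $\DD$, let $\DD^*$ be the union of $\DD$ and of the faces indexed by the simplices of $\mathcal P$. This is a $\Gamma$-stable open subset, and a contractible manifold with corners. Its boundary is covered by the closures of the faces attached to good subspaces. Their non-empty intersections are contractible and the nerve of the cover is $\mathcal P$. As in \cite[\S 8.4]{BS}, the boundary has the homotopy type of $\mathcal P$. By Lemma \ref{lem_building}, the homology of $(\DD^*,\partial\DD^*)$ is $\St$, placed in degree $s$. The map from absolute to relative chains thus defines a class
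$$\mathbf e\in H^s(\Gamma,\St).$$

Fix an irrational number $\xi\in(0,1/2)$. For regular $v\in D$ and $x\in\Z^k$, put
$$\tilde v=v+x+\xi b,\qquad \DD_{\tilde v}=\{z\in\DD:\tilde v\perp z\}.$$
This is empty or a co-oriented submanifold of codimension $s$. Fix $x$ and $Q(v)$, and let $v$ vary in a lattice. We claim that the $\DD_{\tilde v}$ are closed in $\DD^*$ and form a locally finite family. Let $|\cdot|_z$ be the majorant norm attached to $z$. If $z\in\DD_{\tilde v}$ then $|\tilde v|_z^2=2Q(\tilde v)$ is fixed, which gives local finiteness in $\DD$. Now take a boundary point, and a rational vector $e$ with $(e,b)\neq0$ in a subspace of its flag. Then $|e|_z\to0$ as $z$ tends to this point. On the other hand $|(\tilde v,e)|\leq|\tilde v|_z|e|_z$, and the left-hand side is bounded below by a positive constant because $\xi$ is irrational. So a neighbourhood of the point meets none of the $\DD_{\tilde v}$, which proves the claim.

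We can therefore define, on simplices of $\DD^*$ in general position,
$$a_{\nu,x}(\sigma,\phi)=\sum_{v\in D,\ Q(v)=\nu}(\sigma\cdot\DD_{\tilde v})\,\phi(v).$$
This is a $\Gamma$-invariant cocycle which vanishes on the chains of $\partial\DD^*$. It induces a map $a_{\nu,x}:\St\otimes\cS\to\mathcal O$. On simplices of $X$ it equals $a_\nu$, since $\Q^k$ is orthogonal to every $z(x')$ with $x'\in X$. Write $\mathbf e\cap y=\sum_j\sigma_j\otimes\phi_j$ in $H_0(\Gamma,\St\otimes\cS\otimes R)$, where the $\sigma_j$ are apartments of good frames and $\phi_j\in\cS$. If $y$ has level $N$, we take $\phi_j\in\cS(N)$. We obtain
\begin{equation}\label{eq_coeff}
\langle a_\nu,y\rangle=\sum_ja_{\nu,x}(\sigma_j,\phi_j)\quad\text{in }R,\text{ for all }\nu\in\Q\text{ and }x\in\Z^k.
\end{equation}
The same holds for $\gamma y$ and the $\gamma\phi_j$, for any $\gamma\in\prod_{r\nmid2p}\SL_2(\Z_r)$.

The apartment $\sigma$ of a good frame is represented by the closure of the flat formed by the planes $\bigoplus_i\R(t_ie_i-t_i^{-1}f_i)$ with $t_i>0$. For a suitable orientation, we get
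\begin{equation}\label{eq_signs}
\sigma\cdot\DD_{\tilde v}=\prod_{i=1}^s\tfrac12\big(\operatorname{sgn}(\tilde v,e_i)+\operatorname{sgn}(\tilde v,f_i)\big).
\end{equation}
There are only finitely many functions $\gamma\phi_j$, so their rational supports lie in one lattice. For every large prime $r$, we can thus choose $\xi_r\in\frac1r\Z\cap(0,1/2)$ so close to $\xi$ that, on this lattice and for the frames of the $\sigma_j$, no sign in \eqref{eq_signs} changes when $\xi$ is replaced by $\xi_r$. Put
$$g_r=\sum_j\sum_{\nu,x}a_{\nu,x}(\sigma_j,\phi_j)\,q^{\nu+Q(x+\xi_rb)}.$$

Recall that Hecke's Eisenstein series of weight one \cite{Hecke} attach to $\varphi\in C_c^\infty(\A_f^2,\mathbf C)$ a modular form
$$c(\varphi)+\sum_{\alpha\beta>0}\operatorname{sgn}(\alpha)\varphi(\alpha,\beta)q^{\alpha\beta},$$
where $c(\varphi)=0$ if $\varphi$ vanishes on both axes. This construction is equivariant for the Weil representation of the hyperbolic plane, as one sees by a partial Fourier transform. The function $\phi_j\otimes1_{\xi_rb+\widehat\Z^k}$ vanishes on the hyperplanes $e_i^\perp$ and $f_i^\perp$ of the frame of $\sigma_j$. Decompose it into pure tensors along this frame. By \eqref{eq_signs}, $g_r$ is a sum of products of $s$ such Eisenstein series and of a positive definite theta series. So $g_r$ is a modular form of weight $w$ with coefficients in $\mathcal O$. Moreover, if $\gamma$ is trivial at $2pr$, then $\gamma g_r$ is obtained by replacing each $\phi_j$ by $\gamma\phi_j$.

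Let $\vartheta=\sum_{x\in\Z}q^{x^2}$ and $\theta_r=\vartheta\cdot\sum_{x\in\Z}q^{(x+\xi_r)^2}$. The form $\theta_r$ has weight one and leading coefficient $1$, and it is fixed by $\SL_2(\Z_{r'})$ for $r'\nmid2r$. By \eqref{eq_coeff}, for $\gamma$ trivial at $2pr$ we have
\begin{equation}\label{eq_congruence}
\gamma g_r\equiv\Theta(\gamma y)\,\vartheta^{k-2}\theta_r\pmod{p^t}.
\end{equation}
Assertion (\ref{theta_i}) now follows from the $q$-expansion principle.

We turn to (\ref{theta_ii}). Let $r\neq r'$ be large primes. By \eqref{eq_congruence} we have $g_r\theta_{r'}\equiv g_{r'}\theta_r$. An element $\gamma\in\SL_2(\Z_r)$ fixes $\theta_{r'}$, and it fixes $g_{r'}$ modulo $p^t$. Applying it and cancelling $\theta_{r'}$, we get
$$\gamma g_r\equiv\Theta(y)\,\vartheta^{k-2}\cdot\gamma\theta_r\pmod{p^t}.$$
By \eqref{eq_congruence} and our assumption, this holds for all $\gamma$ in $\mathcal K=\prod_{r''\nmid N}\SL_2(\Z_{r''})$. Suppose that $\Theta(y)\neq0$. Then $g_r=\varpi g$, where $\varpi\in\mathcal O\smallsetminus p^t\mathcal O$ and $g$ is integral and non-zero modulo $\mathfrak m$. Each of the $I$ distinct $\mathcal K$-translates of $g$ is non-zero modulo $\mathfrak m$, and its coefficients with exponent at most $B(N)$ lie in $\mathfrak m$. Their product has weight $Iw$ on $\Gamma(N)$, and contradicts Sturm's bound.
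\end{proof}

\subsection{Construction of a tame derivative}\label{sec_local}
This paragraph is local. Let $\ell\equiv1\pmod{p^{2t}}$ be a prime, and let $p^a$ be the largest power of $p$ dividing $\ell-1$. Fix a surjective homomorphism $\log:\Q_\ell^\times\to\Z/p^t\Z$ with $\log(\ell)=0$. Let $G_\ell=\PGL_n(\Q_\ell)$ and $\cS_\ell=C_c^\infty(M_n(\Q_\ell))$, and let $\phi^0$ be the characteristic function of $M_n(\Z_\ell)$. Since $\ell=1$ in $R$, each closed subgroup of $G_\ell$ has an $R$-valued Haar measure giving volume $1$ to all its open pro-$\ell$ subgroups. We always use this measure.

Let $T_0$ be the diagonal torus and $\Delta\simeq(\Z/p^a\Z)^{n-1}$ its $p$-power torsion. Let $\tau_j\in T_0$ have $j$th entry $\ell$ and other entries $1$. The elements $\tau_1,\ldots,\tau_{n-1}$ are a basis of a lattice $\Lambda$, and we denote by $J$ the augmentation ideal of $R[\Lambda]$. For $x\in T_0$ and $j<n$, put $\log_j(x)=\log(x_j/x_n)$. These are the coordinates of a homomorphism $\log:T_0\to\Lambda\otimes\Z/p^t\Z$. Similarly, the valuation gives $\ord:T_0\to\Lambda$.

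\begin{defn}
A \emph{derived test function} is a tuple $c=(f_0,f_1,\ldots,f_{n-1})$ with $f_0\in\cS_\ell$ and $f_1,\ldots,f_{n-1}\in\cS_\ell^\Delta$, such that
\begin{equation}\label{eq_derived}
(\delta-1)f_0=\sum_{j=1}^{n-1}\log_j(\delta)\,(\tau_j-1)f_j\qquad\text{for all }\delta\in\Delta.
\end{equation}
We say that $c$ \emph{lies above} $\phi\in\cS_\ell^\Delta$ if $f_j\equiv\phi$ modulo $J\cS_\ell^\Delta$ for $1\le j\le n-1$.
\end{defn}

Let $\Pi=\Lambda\times\Delta$. Its cohomology is computed by the Koszul complex of the $\tau_j-1$ with values in the cochains of $\Delta$. By \eqref{eq_derived}, the $0$-cochain $f_0$ and the $1$-cocycles $\delta\mapsto\log_j(\delta)f_j$ define a class in $H^{n-1}(\Pi,\cS_\ell)$, which we also denote by $c$.

We shall use the following remark twice. Let a finite group act on an $\ell$-adic manifold, and let $\eta$ be a $1$-cocycle with values in locally constant functions. If $\eta(\delta)(x)=0$ whenever $\delta$ fixes $x$, then $\eta$ is a coboundary, and this remains true with compact supports. Indeed, the assertion is clear on a small invariant neighbourhood of an orbit, and the manifold is a disjoint union of invariant open subsets of such neighbourhoods.

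\begin{prop}\label{prop_existence}
Every $\phi\in\cS_\ell^\Delta$ has a derived test function above it.
\end{prop}
\begin{proof}
For $I\subset\{1,\ldots,n\}$, let $M_I$ be the space of matrices which are block diagonal for $I$ and its complement. Call $\phi$ \emph{admissible} if there are $f_1,\ldots,f_n\in\cS_\ell^\Delta$, all congruent to $\phi$ modulo $J\cS_\ell^\Delta$, such that
\begin{equation}\label{eq_flux}
\sum_{j\in I}(\tau_j-1)f_j\ \text{ vanishes on }M_I\text{, for every }I.
\end{equation}
A matrix fixed by $\delta\in\Delta$ lies in $M_I$ for each level set $I$ of the entries of $\delta$. So \eqref{eq_flux} implies that the right-hand side of \eqref{eq_derived} vanishes at the fixed points of $\delta$, and the above remark provides $f_0$. It remains to show that every $\phi$ is admissible. Admissible functions form a submodule containing $J\cS_\ell^\Delta$.

For a forest $\ff$ with vertices $1,\ldots,n$, let $\cS_\ff\subset\cS_\ell^\Delta$ consist of the functions supported on matrices $x$ with $(x_{ij},x_{ji})\neq(0,0)$ for each edge $\{i,j\}$ of $\ff$. We prove that every $\phi\in\cS_\ff$ is admissible, by descending induction on the number of edges. The forest without edges then gives the proposition.

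For $y\in\R^n$, define integers $k_{ij}(y)=-k_{ji}(y)$ as follows. If $i<j$ are adjacent in $\ff$, or lie in different components, let $k_{ij}(y)=\lfloor y_j-y_i\rfloor$. If $i$ and $j$ lie in the same component, add the values along the path from $i$ to $j$. Put
$$\phi_y(x)=\phi\big((\ell^{k_{ij}(y)}x_{ij})_{i,j}\big),\qquad f_j=\int_{y\in[0,1]^n,\ y_j=0}\phi_y\,dy.$$
The integrand is constant on each of $(n-1)!$ open simplices of equal volume, so $f_j$ is a well-defined element of $\cS_\ff$.

Adding $1$ to $y_j$ replaces $\phi_y$ by $\tau_j\phi_y$, and $\phi_y$ only depends on $y$ modulo the diagonal $\R$. Each domain of integration is a fundamental domain for $\Z^n$ in $\R^n/\R$. Hence the $f_j$ are congruent to each other modulo $J\cS_\ell^\Delta$.

Let $x\in M_I$. If an edge of $\ff$ joins $I$ to its complement, then $\phi_y(x)=0$ for all $y$. Otherwise $y\mapsto\phi_y(x)$ is constant along the lines directed by the characteristic vector of $I$. Such a line enters the unit cube through a face $y_j=0$ and leaves it through a face $y_{j'}=1$, with $j,j'\in I$. The map from entry point to exit point preserves the measure. This gives \eqref{eq_flux}, so $f_1$ is admissible.

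Finally, for each $y$ there is $\tau\in\Lambda$ such that $\phi_y-\tau\phi$ vanishes on the matrices which are block diagonal for the components of $\ff$. This difference is thus a sum of elements of the modules $\cS_{\ff'}$, where $\ff'$ is a forest obtained by adding an edge to $\ff$ (it is zero if $\ff$ is a tree). By induction $\phi_y-\phi$ is admissible. Hence so are $f_1-\phi$ and $\phi$.
\end{proof}

We now compute orbital integrals. Let $v\in M_n(\Q_\ell)$ be regular, let $T_\ell$ be its stabilizer in $G_\ell$, and let $T_\ell^0$ be the maximal compact subgroup of $T_\ell$. Let $E\subset T_\ell$ be a torsion-free discrete cocompact subgroup, and put
$$h(E)=[T_\ell:ET_\ell^0],\qquad\Omega=E\backslash G_\ell .$$
We view $f\in\cS_\ell$ as the function $g\mapsto f(g^{-1}vg)$ in $C_c^\infty(\Omega)$. The group $\Delta$ acts freely on $\Omega$ on the right, so we have a map
$$\mu_E:H^{n-1}(\Pi,\cS_\ell)\to H^{n-1}(\Pi,C_c^\infty(\Omega))=C_c^\infty(\Omega/\Delta)_\Lambda\xrightarrow{\ \int\ }R.$$
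Explicitly, choose locally constant functions $L_j$ on $\Omega$ with $L_j(g\delta)=L_j(g)+\log_j(\delta)$. Then
\begin{equation}\label{eq_mu}
\mu_E(c)=\int_{\Omega/\Delta}\Big(f_0-\sum_{j=1}^{n-1}(\tau_j-1)(L_jf_j)\Big).
\end{equation}
If $T_\ell$ is split, we identify it with $T_0$ and define the \emph{refined $\mathscr L$-invariant}
$$\mathscr L(E)=\Tr\big(\log\circ\ord|_E^{-1}\circ\, h(E)\big)=\sum_{j=1}^{n-1}\log_j(\epsilon_j),$$
where $\epsilon_j\in E$ satisfies $\ord(\epsilon_j)=\ord(\tau_j^{h(E)})$. Being a trace, it does not depend on the ordering of the eigenvalues of $v$.

\begin{prop}\label{prop_orbital}
The following congruences hold modulo $h(E)R$.
\begin{enumerate}
\item\label{orb_i} If $c$ lies above $0$, then $\mu_E(c)\equiv0$.
\item\label{orb_ii} If $c$ lies above $\phi^0$ and $v$ is not integral over $\Z_\ell$, then $\mu_E(c)\equiv0$.
\item\label{orb_iii} If $c$ lies above $\phi^0$ and the eigenvalues of $v$ are in $\Z_\ell$, then
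$$\mu_E(c)\equiv n!\,\big((\ell-1)/p^a\big)^{n-1}\mathscr L(E).$$
\end{enumerate}
\end{prop}
\begin{proof}
Write $\Q_\ell[v]=\prod_iK_i$ as a product of fields, of degrees $n_i<p$. Let $Z$ be the maximal split subtorus of $T_\ell$ and $M=\prod_i\mathrm{GL}_{n_i}(\Q_\ell)/\Q_\ell^\times$ its centralizer. Since $n_i<p$ and $\ell\equiv1\pmod p$, the profinite group $T_\ell/Z=\prod_iK_i^\times/\Q_\ell^\times$ has order prime to $p$. So $Z$ and $T_\ell$ have the same $p$-power torsion $\Delta_Z$.

We first reduce to an integral over
$$Y=\{g\in G_\ell:g^{-1}Zg\subset T_0\}.$$
Let $\Delta_Z'$ be the group of $p^t$th powers in $\Delta_Z$. If $\delta'\in\Delta_Z'$ and $\delta\in\Delta$ satisfy $\delta'g=g\delta$ in $\Omega$, then $\delta=g^{-1}\delta'g$, because $E$ is torsion-free. Thus $\delta$ has order dividing $p^{a-t}$, and $\log(\delta)=0$. By the remark preceding Proposition \ref{prop_existence}, we can choose the $L_j$ invariant on the left under $\Delta_Z'$. The integrand of \eqref{eq_mu} is then also invariant.

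The stabilizer in $\Delta_Z$ of the image of $g$ in $\Omega/\Delta$ is the $p$-power torsion of $Z\cap gT_0g^{-1}$. This intersection is the torus attached to an intersection of two split subalgebras. If $g\notin Y$ it is a proper subtorus of $Z$. The cardinality of the $\Delta_Z'$-orbit of $g$ is then divisible by $p^{a-t}$, hence by $p^t$. Let $U'$ be a principal congruence subgroup under which the integrand is right invariant. It follows that the complement of $YU'$ contributes $0$ to \eqref{eq_mu}. The set $Y$ is a finite union of cosets $Mg$, each stable under $T_0$ on the right. For $g\in Y$ we have $Y\cap gU'=(M\cap gU'g^{-1})g$, since $\Delta$ injects modulo $U'$. Both $gU'$ and this intersection have volume $1$. Hence \eqref{eq_mu} is the sum of the same integrals taken over the spaces $E\backslash Mg/\Delta$.

Consider one of these integrals. After conjugating $v$ we may assume $g=1$. The integral does not depend on the functions $L_j$ on $E\backslash M$, and we choose them anew. Let $C\supset\Delta_Z$ be the Sylow $p$-subgroup of $T_\ell/E$. The order $h_p$ of $C/\Delta_Z$ is the $p$-part of $h(E)$, and $C/\Delta_Z$ acts freely on $E\backslash M/\Delta$. As $p\nmid n_i$, the block determinants identify the pro-$p$ completions of $T_\ell$ and of the abelianization of $M$. So the projection $T_\ell\to C$ extends to a homomorphism $\rho:M\to C$, and $\Delta=\Delta_Z\times\Delta_1$ with $\Delta_1=\Delta\cap\ker\rho$. The group $\Delta_1$ acts freely on $T_\ell\backslash M$. We take
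$$L_j=L_j'+L_j'',\qquad L_j''=\log_j\circ\,\pi\circ\rho,$$
where $L_j'$ is a function on $T_\ell\backslash M$ with the required behaviour under $\Delta_1$, and $\pi:C\to\Delta_Z$ is a $\Delta_Z$-equivariant map. The integrand becomes
$$\Big(f_0-\sum_j(\tau_j-1)(L_j'f_j)\Big)-\sum_jL_j''\cdot(\tau_j-1)f_j-\sum_j\big((\tau_j-1)L_j''\big)\cdot\tau_jf_j.$$
The first term is invariant under $C$, so its integral lies in $h_pR$. The second term vanishes by \eqref{eq_derived}, since $\Delta_Z$ fixes the conjugates of $v$ under $M$. For the third term, the sum of $(\tau_j-1)L_j''$ over an orbit of $C/\Delta_Z$ is $\log_j$ of the transfer of $\rho(\tau_j)$ to $\Delta_Z$, and this transfer is $\rho(\tau_j)^{h_p}$. So the integral is congruent to
\begin{equation}\label{eq_levi}
-\sum_j\log_j\big(\rho(\tau_j)^{h_p}\big)\int_{C\backslash(E\backslash M/\Delta)}f_j .
\end{equation}
The last integral is a $\Lambda$-invariant linear form on $\cS_\ell^\Delta$. If $c$ lies above $\phi$, we may therefore replace each $f_j$ by $\phi$. This proves (\ref{orb_i}) and (\ref{orb_ii}).

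In case (\ref{orb_iii}) we have $M=T_\ell$, and $Y$ consists of $n!$ cosets. On each of them $\phi^0=1$, and the integral in \eqref{eq_levi} equals $(h(E)/h_p)((\ell-1)/p^a)^{n-1}$. Moreover $\rho(\tau_j)^{h(E)}=\rho(\tau_j^{h(E)}\epsilon_j^{-1})$ with $\tau_j^{h(E)}\epsilon_j^{-1}\in T_\ell^0$, so its image under $\log_j$ is $-\log_j(\epsilon_j)$. The formula follows.
\end{proof}

\subsection{The Fourier coefficients of the derived series}\label{sec_global}
Let $\ell$ be as in \S\ref{sec_local}. Let $\fl$ be a place of $F$ with $F_\fl=\Q_\ell$ and $D_\fl\simeq M_n(\Q_\ell)$. A superscript $\fl$ denotes the finite adelic points away from $\fl$. We fix a compact open subgroup $U=\prod_{\fv\neq\fl}U_\fv$ of $G^\fl$, one of whose factors is torsion-free, and continuous homomorphisms
$$\lambda_1,\ldots,\lambda_u:U\to\Z/p^t\Z .$$
Let $\phi\in C_c^\infty(D^\fl,\mathcal O)$ be invariant under $U$ and supported on elements which are regular at $\fp$.

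Let $v\in D$ generate a totally real field $K$ of degree $n$, let $T$ be its stabilizer and let $g\in G^\fl$. Put
$$U_{v,g}=T^\fl\cap gUg^{-1},\qquad E_{v,g}=\Gamma\cap U_{v,g},\qquad E^0_{v,g}=E_{v,g}\cap T_\ell^0 .$$
By Dirichlet's theorem, $E_{v,g}$ is a free abelian group of finite rank and $E^0_{v,g}$ is a direct summand of rank $u$. Each complement $E$ of $E^0_{v,g}$ in $E_{v,g}$ is discrete and cocompact in $T_\ell$. Let $h_{v,g}=[T^\fl:(\Gamma\cap T(F))U_{v,g}]$. We have
\begin{equation}\label{eq_class_number}
h_{v,g}\cdot h(E)=\big[T(\A_{F,f}):(\Gamma\cap T(F))\,U_{v,g}\,T_\ell^0\big]\equiv0\pmod{\#A_K}.
\end{equation}
Indeed, $A_K$ is the $p$-part of the quotient of $T(\A_{F,f})/T(F)$ by the image of the maximal compact subgroup of $T(\A_{F,f})$. Here we use that this compact subgroup, modulo the image of $\widehat{\mathcal O}_K^\times$, is killed by $n$.

\begin{prop}\label{prop_coefficients}
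To $\phi$ and a derived test function $c$ one can attach a class $y(\phi,c)\in H_s(\Gamma,\cS\otimes R)$ with the following properties.
\begin{enumerate}
\item It is bilinear in $(\phi,c)$ and equivariant for $\SL_2(\Z_r)$, $r\nmid2p$. It has level $N$ if $\ell\nmid N$ and $\phi\otimes\phi^0\in\cS(N)$.
\item We have
\begin{equation}\label{eq_expansion}
\Theta(y(\phi,c))=\sum_vq^{Q(v)}\sum_{g\in T^\fl\backslash G^\fl/U}\phi(g^{-1}vg)\,h_{v,g}\sum_En_E\,\mu_E(c).
\end{equation}
Here $v$ runs through the conjugacy classes of elements of $D$ generating a totally real field of degree $n$, and $E$ through finitely many complements of $E^0_{v,g}$ in $E_{v,g}$. The coefficients $n_E\in R$ satisfy
$$\sum_En_E=\pm\det\big(\lambda_i(g^{-1}\eta_jg)\big)_{1\le i,j\le u}$$
for a basis $(\eta_j)$ of $E^0_{v,g}$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $G^\fl=\bigsqcup_i\Gamma g_iU$ and $\Gamma_i=\Gamma\cap g_iUg_i^{-1}$. Each $\Gamma_i$ is a torsion-free cocompact lattice in $G(F\otimes\R)\times G_\ell$. The cup product of the $\lambda_j$ gives a class $\mathfrak S\in H^u(\Gamma_i,R)$.

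Let $\cH=C_c^\infty(G_\ell)$, on which $\Gamma_i$ acts by left translations and $\Pi$ by right translations. For a subgroup $\Gamma'\subset\Gamma_i$, consider the complex of $R[\Pi]$-modules
$$\cC(\Gamma')=\Z\otimes^{\mathbf L}_{\Z[\Gamma']}\cH .$$
It is the direct limit, under transfer maps, of the chain complexes of the manifolds $\Gamma'\backslash(X\times G_\ell/U')$, where $U'$ runs through the principal congruence subgroups. These manifolds have dimension $s+u$, and $\Delta$ acts freely on them. So $\cC(\Gamma')$ and $\cC(\Gamma')\otimes\cS_\ell$ have trivial Tate cohomology for $\Delta$. For any bounded complex $\mathcal M$ with this property, the norm of $\Delta$ and Poincar\'e duality for $\Lambda$ give natural isomorphisms
\begin{equation}\label{eq_duality}
H^{n-1-j}(\Pi,\mathcal M)\simeq H_j(\Pi,\mathcal M).
\end{equation}

For $\Gamma'=\Gamma_i$ the manifolds are compact and oriented. Their fundamental classes give a $\Pi$-invariant element of the top homology, hence a morphism $R[s+u]\to\cC(\Gamma_i)$ in the derived category. We get maps
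$$H^{n-1}(\Pi,\cS_\ell)\to H^{n-1-s-u}(\Pi,\cC(\Gamma_i)\otimes\cS_\ell)\simeq H_{s+u}(\Gamma_i\times\Pi,\cH\otimes\cS_\ell)\to H_{s+u}(\Gamma_i,\cS_\ell),$$
the last one being induced by $\psi\otimes f\mapsto\int\psi(g)\,gf\,dg$. Take the cap product of the image of $c$ with $\mathfrak S$, tensor it with the $\Gamma_i$-invariant function $g_i\phi$, push it forward to $\Gamma$ and sum over $i$. This defines $y(\phi,c)$, and (i) is clear.

The cocycle $a_\nu$ is a sum over the $\Gamma_i$-orbits of elements $v$. Consider one orbit with $X_v\neq\emptyset$ and $(g_i\phi)(v)\ne0$. Let $\Gamma_v\subset\Gamma_i$ be the stabilizer of $v$, and $\Gamma_v^0=\Gamma_v\cap T_\ell^0$. Leaving aside the factor $(g_i\phi)(v)$, the part of $a_\nu$ coming from this orbit is obtained from the cocycle
$$\sigma\otimes\psi\otimes f\longmapsto\sum_{v'\in\Gamma_i\cdot v}(\sigma\cdot X_{v'})\,[v']\otimes\big(g\mapsto\psi(g)f(g^{-1}v'g)\big)\ \in\ \Z[\Gamma_i/\Gamma_v]\otimes\cH$$
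by summing over $v'$ and integrating over $g$. By Shapiro's lemma, this cocycle gives a morphism $\cC(\Gamma_i)\otimes\cS_\ell\to\cC(\Gamma_v)[s]$. Composing with the fundamental class, we get a morphism
$$\Phi:\cS_\ell[u]\to\cC(\Gamma_v).$$

Let $E$ be a complement of $\Gamma_v^0$ in $\Gamma_v$. It acts freely and properly on $G_\ell$. So $\cC(\Gamma_v)$ is the Koszul complex of $\Gamma_v/E\simeq\Z^u$ with coefficients in $C_c^\infty(E\backslash G_\ell)$, placed in homological degrees $0,\ldots,u$. Therefore $\Phi$ is determined by its effect on
$$H_u(\cC(\Gamma_v))=C_c^\infty(E\backslash G_\ell)^{\Gamma_v/E}.$$
At a finite level $U'$, the cap product of the fundamental class with the intersection cocycle is the sum of the fundamental classes of the tori making up $\Gamma_v\backslash(X_v\times G_\ell/U')$, with weights $f(g^{-1}vg)$. So $\Phi$ sends $f$ to the function $g\mapsto f(g^{-1}vg)$, up to a sign independent of $E$ if we orient $\Gamma_v/E\simeq\Gamma_v^0$ by means of $X_v$.

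Let $o_E\in H^u(\Gamma_v,R)$ be the inflation of the orientation class of $\Gamma_v/E$. The cap product with $o_E$ identifies the term of degree $u$ of the Koszul complex with its term of degree $0$. Hence $o_E\cap\Phi$ is the composite $\cS_\ell\to C_c^\infty(E\backslash G_\ell)\to\cC(\Gamma_v)$. By the naturality of \eqref{eq_duality}, if $\mathfrak S$ restricts to $\sum_En_Eo_E$ on $\Gamma_v$, then the orbit of $v$ contributes $\pm(g_i\phi)(v)\sum_En_E\mu_E(c)$.

Such a decomposition of $\mathfrak S$ exists. Indeed, fix one complement $E_1$ and an oriented basis $(\alpha_j)$ of $\Hom(\Gamma_v/E_1,\Z)$. The classes $o_E$ are the products $\bigwedge_j(\alpha_j+\beta_j)$ with arbitrary $\beta_j\in\Hom(\Gamma_v/\Gamma_v^0,\Z)$. By inclusion--exclusion they span $\bigwedge^u\Hom(\Gamma_v,\Z)$. Restricting to $\Gamma_v^0$ gives the value of $\sum_En_E$.

It remains to group the terms. By weak approximation $T(F)$ meets every component of $G(F\otimes\R)$, so the conjugacy class of $v$ is a single $\Gamma$-orbit. The pairs formed by an index $i$ and a $\Gamma_i$-orbit in this class correspond to the elements of $(\Gamma\cap T(F))\backslash G^\fl/U$. The term attached to $g$ only depends on $T^\fl gU$, and this double coset accounts for $h_{v,g}$ terms. Absorbing the signs in the $n_E$, we get \eqref{eq_expansion}.
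\end{proof}

\subsection{Choice of the auxiliary primes}
Let $K\in\cF(\cE)$. Let $W_K\subset(K^\times/F^\times)\otimes\Z/p^t\Z$ be the group of classes whose divisor is the sum of a divisor of $F$ and of $p^t$ times a divisor of $K$. Dividing the divisor by $p^t$ gives, since $p\nmid n$, an exact sequence
\begin{equation}\label{eq_selmer}
0\to(\mathcal O_K^\times/\mathcal O_F^\times)\otimes\Z/p^t\Z\to W_K\to A_K[p^t]\to0.
\end{equation}
If $F_\fl=\Q_\ell$ and $\fl$ splits in $K$ as $\mathfrak L_1\cdots\mathfrak L_n$, then $(K\otimes_F F_\fl)^\times/F_\fl^\times=T_0$. The maps $\log_j$ are then defined on $W_K$.

\begin{lem}\label{lem_chebotarev}
Let $K_0,K_1,\ldots,K_m\in\cF(\cE)$, with $m\geq0$. Assume that each $K_i$ with $i\geq1$ is ramified at a place of $F$ where $K_0$ is unramified. For $1\le j\le n-1$, let $x_j\in A_{K_0}$ and $\beta_j\in\Hom(W_{K_0},\Z/p^t\Z)$. There are infinitely many places $\fl$, split in all the $K_i$, with $F_\fl=\Q_\ell$ and $\ell\equiv1\pmod{p^{2t}}$, such that for a suitable choice of $\log$ and of the numbering of the primes above $\fl$:
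\begin{enumerate}
\item for $K_0$, the class of $\mathfrak L_j$ in $A_{K_0}$ is $x_j$, and $\log_j=\beta_j$ on $W_{K_0}$;
\item for $i\geq1$, all the $\log_j$ vanish on $W_{K_i}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L$ be the compositum of the Galois closures of the $K_i$, and $L'=L(\mu_{p^{2t}})$. Let $\Lambda_i$ be the quotient of the permutation module $\Z_p[\Hom_F(K_i,L)]$ by the constants. Since $p\nmid n!$, it is a direct summand of that module, and $\Lambda_i/p$ is a faithful and absolutely irreducible representation of $S_n$. Class field theory and Kummer theory, applied to the conjugates of the $K_i$, give $\Gal(L'/F)$-equivariant homomorphisms
$$\alpha:\Gal(\overline\Q/L')\to A_{K_0}\otimes\Lambda_0,\qquad\kappa_i:\Gal(\overline\Q/L')\to\Hom(W_{K_i},\mu_{p^t})\otimes\Lambda_i .$$
Let $\fl$ be split in $L'$. The value of $\alpha$ at a Frobenius element records the classes of the $\mathfrak L_j$. The value of $\kappa_i$ records the maps $\log_j$, if $\log$ is given on units by the power residue symbol. By Chebotarev's theorem, it suffices to show that $\alpha$ and $\kappa_0$ are surjective, and that the image of $(\alpha,\kappa_0,(\kappa_i)_{i\geq1})$ is the product of the three images.

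The three images have pairwise no common Jordan--H\"older factor, which gives the second assertion. Indeed, a complex conjugation acts by $1$ on $\Lambda_0/p$ and by $-1$ on each $\Lambda_i\otimes\mu_p$. Also $\Lambda_i/p\not\simeq\Lambda_0/p$ for $i\geq1$, by the assumption on ramification.

Suppose that $\alpha$ or $\kappa_0$ is not surjective. Then it vanishes in a simple quotient of its target. Such a quotient is given by a non-zero homomorphism $A_{K_0}\to\mathbf F_p$, or by an element of order $p$ of $W_{K_0}$. By Shapiro's lemma, and since $\mu_p\not\subset K_0$, we obtain a non-zero class in $H^1(F,\mathcal M)$ which dies over $L'$, where $\mathcal M$ is $\Lambda_0/p$ or $\Lambda_0\otimes\mu_p$. But the Sylow $p$-subgroup $P$ of $\Gal(L'/F)$ is central and acts trivially on $\mathcal M$. Thus $H^1(L'/F,\mathcal M)=\Hom(P,\mathcal M^{\Gal(L'/F)})=0$, a contradiction.
\end{proof}

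\subsection{Conclusion of the proof of Theorem \ref{main_thm}}\label{sec_conclusion}
It suffices to find one field $K\in\cF(\cE)$ with $A_K=0$ for every $\cE$. Indeed, we can exclude finitely many given fields by requiring $K$ to be inert at a new place which splits in all of them.

For each partition of $n$, we add to $S$ a place which splits in $F(\mu_p)$, and we prescribe there the unramified algebra with these residue degrees. Every totally real field of degree $n$ with the prescribed completions now has group $S_n$, and so lies in $\cF(\cE)$. Such fields exist by weak approximation and Krasner's lemma. Let $\fv_0$ be the added place at which they are inert.

Choose $K_0\in\cF(\cE)$ such that $\#A_{K_0}=p^t$ is minimal, and assume for a contradiction that $t\geq1$. Let $T=K_0^\times/F^\times$, let $T_\fv^0$ be the maximal compact subgroup of $T(F_\fv)$, and let $v_0$ be an integral generator of $K_0/F$.

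We first choose the auxiliary places. By Lemma \ref{lem_chebotarev} with $m=0$ and by \eqref{eq_selmer}, there are distinct places $\fv_1,\ldots,\fv_u$ and characters $\lambda_i:T^0_{\fv_i}\to\Z/p^t\Z$ which form a basis of $\Hom(\mathcal O_{K_0}^\times/\mathcal O_F^\times,\Z/p^t\Z)$. Since $K_0$ is totally real, there is a further place $\fv_*\nmid p$, split in $K_0$, whose norm is not $1$ modulo $p$. Let $S'$ be a finite set of places containing $S$, the places $\fp,\fv_*,\fv_1,\ldots,\fv_u$, and the divisors of the discriminant of $v_0$.

By Chebotarev's theorem applied to the Frobenius class of $\fv_0$, we can choose a place $\fl_0$ of degree one which is inert in $K_0$ and lies above a prime $\ell_0\equiv1\pmod p$. We may assume that $\ell_0$ is unramified in $F$ and lies below no place of $S'$. Let $D$ be the algebra with invariant $1/n$ at $\fl_0$, $-1/n$ at $\fv_0$, and $0$ elsewhere. We embed $K_0$ in $D$, and fix a maximal order $\mathcal O_D$ containing $\mathcal O_{K_0}$.

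We next define a group $U_\fv$ and a function $\phi_\fv$ at each finite place.
\begin{itemize}
\item If $\fv\notin S'\cup\{\fl_0\}$, then $U_\fv$ is the image of $\mathcal O_{D,\fv}^\times$, and $\phi_\fv$ is the characteristic function of $\mathcal O_{D,\fv}$.
\item If $\fv\in S'$, let $U'_\fv$ be a small torsion-free compact open subgroup normalized by $T_\fv^0$. We take $U_{\fv}=T_\fv^0U'_\fv$ for $\fv\neq\fv_*$, and $U_{\fv_*}=U'_{\fv_*}$. We extend $\lambda_i$ to $U_{\fv_i}$, trivially on $U'_{\fv_i}$. Let $B_\fv$ be a compact open neighbourhood of $v_0$ in $K_0\otimes_FF_\fv$, so small that its elements generate this algebra and have pairwise distinct characteristic polynomials. We let $\phi_\fv$ be the characteristic function of the set of $U_\fv$-conjugates of elements of $B_\fv$.
\item At $\fl_0$, we take for $U_{\fl_0}$ the compact group $G(F_{\fl_0})$. We let $\phi_{\fl_0}$ be the characteristic function of the set of elements whose reduced norm lies in $\ell_0+\ell_0^2\Z_{\ell_0}$.
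\end{itemize}
Let $\phi=\bigotimes_\fv\phi_\fv$, and let $\widehat\phi$ be its image under the Weyl element of $\SL_2(\Z_{\ell_0})$. These two functions differ only at $\fl_0$. If $v\in D$ is conjugate at each place of $S$ to an element of the support of $\phi_\fv$, then $F[v]\in\cF(\cE)$. If this also holds at $\fl_0$, then $F[v]$ is ramified at $\fl_0$.

The support of $\phi_{\fl_0}$ is a union of $(\ell_0^n-1)/(\ell_0-1)$ cosets of the square of the maximal ideal of $\mathcal O_{D,\fl_0}$. Since $v_0$ is integral, $\widehat\phi_{\fl_0}(v_0)$ is the volume of this support, up to a root of unity. As $(\ell_0^n-1)/(\ell_0-1)\equiv n\pmod p$, we find
\begin{equation}\label{eq_unit}
\widehat\phi(v_0)\in\mathcal O^\times .
\end{equation}

There are only finitely many totally real characteristic polynomials with bounded denominators and with $Q$ bounded. After shrinking $B_\fp$, we may thus assume that $v_0$ represents the only totally real conjugacy class with $Q(v)=Q(v_0)$ whose adelic orbit meets the support of $\widehat\phi$.

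Choose $N$, divisible by $2p\ell_0$, by the discriminant of $F$ and by the primes below $S'$, such that $\phi\in\cS(N)$. Let $K_1,\ldots,K_m$ be the totally real fields $F[v]$ such that $Q(v)\leq B(N)$ and the adelic orbit of $v$ meets the support of $\phi$. They are finite in number and ramified at $\fl_0$, whereas $K_0$ is unramified there.

We now choose $\fl$. Since $A_{K_0}=A_{K_0}[p^t]\neq0$, there are $x\in A_{K_0}$ and $\beta:A_{K_0}\to\Z/p^t\Z$ with $\beta(x)\neq0$. We view $\beta$ as a character of $W_{K_0}$ via \eqref{eq_selmer}. Apply Lemma \ref{lem_chebotarev} with $(x_1,\beta_1)=(x,\beta)$ and $(x_j,\beta_j)=(0,0)$ for $j>1$. We get a place $\fl$, and we may assume $\ell\nmid N$. By Proposition \ref{prop_existence}, there is a derived test function $c$ above $\phi^0$. Omitting the factors of $U$, $\phi$ and $\widehat\phi$ at $\fl$, we put
$$y=y(\phi,c),\qquad\widehat y=y(\widehat\phi,c).$$

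Every field $K$ occurring in \eqref{eq_expansion}, for $\phi$ or $\widehat\phi$ and for any derived test function, lies in $\cF(\cE)$. So $p^t$ divides $\#A_K$, and by \eqref{eq_class_number} we have
\begin{equation}\label{eq_key}
h_{v,g}\cdot h(E)=0\quad\text{in }R.
\end{equation}
The congruences of Proposition \ref{prop_orbital} therefore determine every term. In particular, elements $v$ which are not integral at $\fl$ contribute nothing to $\Theta(y)$ and $\Theta(\widehat y)$. If $v$ is integral at $\fl$ and $\fl$ splits in $K=F[v]$, then
\begin{equation}\label{eq_term}
h_{v,g}\,\mu_E(c)=n!\,\big((\ell-1)/p^a\big)^{n-1}\sum_{j=1}^{n-1}\log_j\big(\epsilon_j^{h_{v,g}}\big).
\end{equation}
Modulo the divisors of $F$, and after tensoring with $\Z_p$, the divisor of $\epsilon_j^{h_{v,g}}$ is $h_{v,g}h(E)\cdot\mathfrak L_j$. Hence this element lies in $W_K$.

\begin{lem}\label{lem_vanishing}
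We have $\Theta(y)=0$.
\end{lem}
\begin{proof}
The class $y$ has level $N$. For $r\nmid N$, the group $\SL_2(\Z_r)$ fixes $\phi_\fv$ for all $\fv\mid r$ with $\fv\neq\fl$. If $\gamma\in\SL_2(\Z_\ell)$, then $\gamma$ commutes with $\Pi$ and fixes $\phi^0$, so $\gamma c-c$ lies above $0$. By Proposition \ref{prop_orbital} (\ref{orb_i}) and \eqref{eq_key}, we get $\Theta(\gamma y)=\Theta(y)$ for all $\gamma\in\prod_{r\nmid N}\SL_2(\Z_r)$.

The coefficients of $\Theta(y)$ with $\nu\leq B(N)$ only involve the fields $K_1,\ldots,K_m$. They vanish by \eqref{eq_term}, because the $\log_j$ vanish on $W_{K_i}$. We conclude by Theorem \ref{thm_theta} (\ref{theta_ii}).
\end{proof}

\begin{lem}\label{lem_nonvanishing}
We have $\Theta(\widehat y)\neq0$.
\end{lem}
\begin{proof}
We compute the coefficient of $q^{Q(v_0)}$, to which only $v_0$ contributes. We claim that $\widehat\phi(g^{-1}v_0g)\neq0$ implies $g\in T^\fl U$. This is clear at $\fl_0$, and at $\fv\in S'$ it follows from the choice of $B_\fv$. At the other places $v_0$ generates the maximal order of $K_0\otimes_FF_\fv$, so $T(F_\fv)$ acts transitively on the homothety classes of $v_0$-stable lattices. Thus only $g=1$ contributes.

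The group $U_{v_0,1}T_\ell^0$ has index prime to $p$ in $\prod_\fv T_\fv^0$, by the choice of $\fv_*$. This has two consequences. First, $E^0_{v_0,1}\otimes\Z_p=(\mathcal O_{K_0}^\times/\mathcal O_F^\times)\otimes\Z_p$, so that $\sum_En_E$ is a unit by the choice of the $\lambda_i$. Second, $h_{v_0,1}h(E)=p^th_0$, where $h_0$ is prime to $p$ and independent of $E$.

The image of $\epsilon_j^{h_{v_0,1}}$ in $A_{K_0}$ under \eqref{eq_selmer} is $h_0$ times the class of $\mathfrak L_j$. So for every $E$, the sum in \eqref{eq_term} equals
$$\sum_j\beta_j(h_0x_j)=h_0\,\beta(x).$$
By \eqref{eq_unit} and since $p\nmid n!$, the coefficient of $q^{Q(v_0)}$ is a unit times $\beta(x)$. It is therefore non-zero.
\end{proof}

The class $\widehat y$ is the image of $y$ under an element of $\SL_2(\Z_{\ell_0})$. So Lemmas \ref{lem_vanishing} and \ref{lem_nonvanishing} contradict Theorem \ref{thm_theta} (\ref{theta_i}). Hence $t=0$, and Theorem \ref{main_thm} is proved. \qed

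\section{Applications}

\subsection{Prescribed $p$-class groups}
We prove Theorem \ref{thm_realization}. Let $F_0$ be a totally real field of degree $d$ with $p$-class group $A$. Write $m=n_1\cdots n_k$ with primes $n_i<p$. By Theorem \ref{main_thm}, there is a tower of totally real fields $F_0\subset F_1\subset\cdots\subset F_k$ with $[F_i:F_{i-1}]=n_i$, all of which have $p$-class group $A$. There are infinitely many choices for the last step. \qed

\subsection{Iwasawa invariants}
We prove Theorem \ref{thm_iwasawa}. Theorem \ref{main_thm} gives infinitely many $K\in\cF(\cE)$ with $p\nmid h_K$. Each of them has a single place above $p$, because $\cE_\fp$ is a field. This place is the only one which can ramify in the cyclotomic $\Z_p$-extension of $K$. It is totally ramified there, since $K$ has no unramified cyclic extension of degree $p$. A theorem of Iwasawa \cite{Iwasawa} states that in a cyclic $p$-extension which is totally ramified at one place and unramified elsewhere, the class number of the top field is prime to $p$ if that of the base field is. So every layer has class number prime to $p$. \qed

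\end{document}
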